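\documentclass[runningheads,envcountsame]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\cw}{\operatorname{cw}}
\newcommand{\nlc}{\operatorname{nlc}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\col}[1]{\mathsf{#1}}

\title{Complexity and Recognisability of Clique-Width and NLC-Width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We study the graphs whose clique-width or NLC-width is at most a fixed number $k$.
Our approach is to read a branch of a graph expression as a sequence of steps, during which labels are active over intervals of time.
We prove that deciding whether a graph has clique-width at most $k$ is NP-complete for every fixed $k\ge 59$.
For NLC-width, which is within a factor two of clique-width, we show that the same problem can be solved in quadratic time for every fixed $k$.
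Our constructions also show that the graphs of NLC-width at most $k$ form a recognisable class, whereas for $k\ge 59$ those of clique-width at most $k$ are neither recognisable nor definable in counting MSO.
\end{abstract}

\section{Introduction}

Width parameters tie graph algorithms to automata theory: a graph of small width is the value of a term over a finite alphabet, and its monadic second-order (MSO) properties can be decided by an automaton reading that term.
The classical instance is tree-width \cite{Courcelle90}, for which graphs of width at most $k$ can be recognised in linear time for each fixed $k$ \cite{Bodlaender96}.
An exact fixed-parameter algorithm was later found for rank-width as well \cite{HO08}.

For dense graphs, the standard terms are \emph{$k$-expressions}, which build a graph using $k$ vertex labels.
The least possible $k$ is the \emph{clique-width} of the graph \cite{CER93,CO00}, and MSO properties can be evaluated in linear time on a given $k$-expression \cite{CMR00}.
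A slightly different set of operations defines \emph{NLC-width} \cite{Wanke94}, and the two parameters differ by a factor of at most two \cite{Johansson98}.

Whether graphs of clique-width at most $k$ can be recognised in polynomial time for every fixed $k$ is a long-standing question \cite{CHLRR12,FRRS09}.
Polynomial algorithms are known for clique-width at most three \cite{CHLRR12}, for NLC-width at most two \cite{Johansson00}, and for clique-width on inputs of bounded tree-width \cite{EGW03}.
Both parameters are NP-hard to compute when $k$ is part of the input \cite{FRRS09,GW05}, but these reductions produce graphs of unbounded width.
For fixed $k$ there are approximation algorithms, which use exponentially many labels \cite{OS06,FK22}.
To our knowledge, the exact problem has remained open for every $k\ge 4$ in the case of clique-width and for every $k\ge 3$ in the case of NLC-width.

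Here we answer the question for both parameters, and the answers differ.
Deciding whether a graph has clique-width at most $59$ is NP-complete, and the same holds for every larger bound.
Computing NLC-width is fixed-parameter tractable.
Hardness for a fixed bound was previously known for twin-width \cite{BBD22} and mim-width \cite{BBD25}.

Our approach has a parallel in concurrency theory.
Amrane, Bazille, Fahrenberg and Fortin \cite{ABFF24} study executions in which each event is active during an interval of time and boundedly many events are active at once.
They cut such an execution into steps, pass to a \emph{sparse} decomposition in which neighbouring steps of the same kind have been merged, and apply automata theory over a finite alphabet of steps.
We use none of their theorems, but our treatment of a branch of an expression is similar.
The steps are the unions along the branch, and the events are the sets of vertices that occupy a label.

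For NLC-width, we split the graph into two parts with a simple connection, and regard them as two processes competing for labels.
Their steps can be rescheduled, without using more labels, so that they alternate a bounded number of times.
After merging neighbouring steps of the same process, a description of bounded size remains, and this yields a tree automaton.
The rescheduling argument descends from the typical sequences of Bodlaender and Kloks \cite{BK96} and from the dealternation lemmas for tree-width \cite{BP22} and rank-width \cite{KS24}.
The passage to an automaton is the Myhill-Nerode method of Fellows and Langston \cite{FL89}.

For clique-width, no such rescheduling exists.
A label held by one process may be able to receive a vertex of the other process at a single instant, and at no earlier or later time.
We build one long process that offers such instants and many short ones that consume them, and thereby encode bin packing.
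Forcing an expression to be almost linear is also a step in the reduction of Fellows, Rosamond, Rotics and Szeider \cite{FRRS09}, and packing items between rigid walls is familiar from bandwidth \cite{GGJK78}.

We proceed as follows.
Section~\ref{sec:expr} recalls the two kinds of expressions and describes them by partitions, and Section~\ref{sec:steps} introduces step sequences.
Section~\ref{sec:rec} defines recognisability and contains the main theorem.
Its assertion on NLC-width is proved in Section~\ref{sec:nlc} and its assertion on clique-width in Section~\ref{sec:cw}.
These two sections are independent of each other.

\section{Expressions and Derivations}\label{sec:expr}

Graphs are finite, simple and undirected, and $[k]=\{1,\dots,k\}$.
Two non-empty vertex sets are \emph{complete} to each other if every vertex of one is adjacent to every vertex of the other; such sets are disjoint.
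A \emph{$k$-graph} is a non-empty graph whose vertices carry labels from $[k]$.

A \emph{$k$-expression} builds a $k$-graph from single labelled vertices by three operations: disjoint union, changing all labels $i$ to $j$, and adding all edges between labels $i$ and $j$, where $i\ne j$.
An \emph{NLC $k$-expression} uses two operations instead.
A \emph{relabelling} applies a map $[k]\to[k]$ to the labels.
For $J\subseteq[k]^2$, the \emph{product} $G_1\times_J G_2$ is the disjoint union together with all edges between label $i$ in $G_1$ and label $j$ in $G_2$, for $(i,j)\in J$.
The least $k$ for which some labelling of $G$ can be built is written $\cw(G)$ in the first case and $\nlc(G)$ in the second.
We have $\nlc(G)\le\cw(G)\le2\nlc(G)$ \cite{Johansson98}.

A \emph{layout} of $G$ is a rooted binary tree whose leaves are the vertices of $G$.
We identify each node with the set of leaves below it.
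A \emph{$k$-derivation} is a layout with a partition $P_U$ of each node $U$ into at most $k$ \emph{classes}, such that whenever $U$ has children $U_1$ and $U_2$:
\begin{description}
\item[(D1)] each class of $P_{U_1}$ or $P_{U_2}$ is contained in a class of $P_U$;
\item[(D2)] if $a\in U_1$ and $b\in U_2$ are adjacent, then their classes in $P_U$ are complete to each other.
\end{description}
Layouts and derivations may be restricted to any non-empty set of vertices, by deleting the other leaves and suppressing nodes with one child.
The next lemma is a variant of known characterisations \cite{CHMPR15,HS15}.

\begin{lemma}\label{lem:der}
We have $\cw(G)\le k$ if and only if $G$ has a $k$-derivation.
\end{lemma}

\begin{proof}
The unions of a $k$-expression form a layout.
Let $P_U$ be the partition by labels just after the union at $U$.
Equal labels stay equal, which gives (D1).
An edge $ab$ as in (D2) is added after this union, by an operation which also joins the whole class of $a$ to the whole class of $b$.

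Conversely, we build $G[U]$ with label partition $P_U$ by induction.
By (D1), we can relabel the expression for $U_i$ so that its label partition is the restriction of $P_U$.
After permuting the labels throughout each of the two expressions, their union has label partition $P_U$.
We then join each pair of classes that is linked by an edge between $U_1$ and $U_2$.
By (D2), this adds only edges of $G$. \qed
\end{proof}

\begin{lemma}\label{lem:share}
In a derivation, let $a$ and $a'$ be in the same class of $P_U$, and let $U_1$ be the child of $U$ that contains $a$.
Then every neighbour of $a$ outside $U_1$ is adjacent to $a'$.
In particular, $a$ and $a'$ have the same neighbours outside $U$.
\end{lemma}

\begin{proof}
Let $b\notin U_1$ be adjacent to $a$.
The least node containing $a$ and $b$ is $U$ or an ancestor of $U$.
There $a$ and $a'$ share a class by (D1), and (D2) applies. \qed
\end{proof}

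For NLC-width the partitions can be chosen independently at each node; compare \cite{MU10}.
A set $C\subseteq U$ is \emph{uniform in $U$} if its vertices have the same neighbours outside $U$.
The maximal uniform sets are the \emph{groups} of $U$, and they partition $U$.
For disjoint $U_1$ and $U_2$, let $\cost(U_1,U_2)$ be the least size of a partition of $U=U_1\cup U_2$ such that, for each class $C$, the set $C$ is uniform in $U$ and $C\cap U_i$ is uniform in $U_i$ for $i=1,2$.
A layout is \emph{$k$-good} if the two children of every inner node have cost at most $k$.

\begin{lemma}\label{lem:good}
For $k\ge1$, we have $\nlc(G)\le k$ if and only if $G$ has a $k$-good layout.
Every $k$-good layout underlies an NLC $k$-expression for $G$ in which each inner node is a product followed by a relabelling.
\end{lemma}

\begin{proof}
In an NLC $k$-expression, the label partition just after a product witnesses that the cost is at most $k$.

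Conversely, we build $G[U]$, with any prescribed injective labelling of its groups, by induction on a $k$-good layout.
Each group $W$ of $U$ is a union of $n_1(W)$ groups of $U_1$ and $n_2(W)$ groups of $U_2$.
A partition witnessing the cost has at least $n(W)=\max(n_1(W),n_2(W))$ classes inside $W$, so $\sum_W n(W)\le k$.
Reserve $n(W)$ labels for each $W$, and for $i=1,2$ use them to label injectively the groups of $U_i$ inside $W$.
Adjacency between $U_1$ and $U_2$ depends only on the groups, so a product creates $G[U]$.
Each label occurs in a single group of $U$, so a relabelling finishes the construction. \qed
\end{proof}

\begin{example}
Take the path $abcd$, with $U_1=\{a,b\}$ and $U_2=\{c,d\}$.
The classes $\{a,d\}$ and $\{b,c\}$ witness that $\cost(U_1,U_2)=2$.
They violate (D2), because $b$ and $c$ are adjacent.
A derivation may use $\{a,d\}$, $\{b\}$ and $\{c\}$.
\end{example}

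\section{Step Sequences}\label{sec:steps}

A \emph{step sequence} in a layout is a chain of nodes $M_0\subset M_1\subset\dots\subset M_n$ in which $M_t$ is the parent of $M_{t-1}$.
The other child $S_t=M_t\setminus M_{t-1}$ is the \emph{step} at time $t$.
For $a\in S_t$ we write $\theta(a)=t$.
In a derivation we abbreviate $P_{M_t}$ to $P_t$.
For two vertices $a$ and $a'$ in one class of $P_t$, Lem.~\ref{lem:share} gives the following rules.
\begin{description}
\item[(S1)] If $a\in S_t$, then every neighbour of $a$ outside $S_t$ is adjacent to $a'$.
\item[(S2)] If $a\in M_{t-1}$, then every neighbour of $a$ outside $M_{t-1}$ is adjacent to $a'$.
\end{description}

\begin{example}\label{ex:instant}
Let $y\in M_{t-1}$ and $x\in S_t$, and let a third vertex $z$ be adjacent to $x$ but not to $y$.
By (S1), $x$ can enter the class of $y$ on arrival only if $\theta(z)=t$, so that the edge $xz$ is created inside the step.
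In an NLC expression, $z$ could also have arrived at any earlier time.
Section~\ref{sec:cw} is built on this difference.
\end{example}

Suppose now that the vertices are divided into two non-empty sets $X$ and $Y$.
A set is \emph{mixed} if it meets both.
A mixed node is a \emph{fork} if both of its children are mixed, and a \emph{meet} if neither is.
Any other mixed node has one mixed child and one child contained in $X$ or in $Y$; it is accordingly an \emph{$X$-node} or a \emph{$Y$-node}.
A \emph{run} is a maximal path of $X$-nodes or a maximal path of $Y$-nodes.
Forks, meets and runs are called \emph{phases}.
They partition the mixed nodes and form a rooted tree with at most two children per phase, whose leaves are the meets.
This tree is our counterpart of a sparse step decomposition.

\section{Recognisability}\label{sec:rec}

A \emph{$q$-context} is a graph $Y$, possibly empty, in which each vertex carries a subset of $[q]$.
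For a $q$-graph $X$, the graph $X\otimes Y$ is the disjoint union of $X$ and $Y$ together with all edges $xy$ such that the label of $x$ belongs to the set of $y$.
Given a class $\mathcal C$ of graphs, we write $X\equiv X'$ if
\[
X\otimes Y\in\mathcal C\iff X'\otimes Y\in\mathcal C\qquad\text{for all $q$-contexts $Y$}.
\]
An NLC operation followed by a context acts as a context, so $\equiv$ is a congruence for the NLC operations.
The class $\mathcal C$ is \emph{recognisable} if $\equiv$ has finite index for every $q$.

Counting MSO (CMSO) has quantifiers over vertices and vertex sets, the adjacency predicate, and predicates for the cardinality of a set modulo a constant.
Every CMSO-definable class is recognisable \cite{CE12}.
We can now state our result.

\begin{theorem}\label{th:main}
Let $k\ge1$.
\begin{enumerate}
\item The class of graphs of NLC-width at most $k$ is recognisable.
Given $k$ and a graph $G$ with $n$ vertices, one can decide whether $\nlc(G)\le k$ in time $f(k)\cdot n^2$, for a computable function $f$.
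\item If $k\ge59$, then deciding whether a given graph has clique-width at most $k$ is NP-complete, and the class of these graphs is not recognisable.
\end{enumerate}
\end{theorem}

\begin{corollary}
Unless $\mathrm{P}=\mathrm{NP}$, there is no function $g$ such that $\cw(G)\le k$ can be decided in time $n^{g(k)}$.
For $k\ge59$, no CMSO sentence defines the graphs of clique-width at most $k$.
\end{corollary}

The second statement needs no complexity assumption.
It concerns the exact bound $k$, and should be distinguished from work on defining decompositions whose width is merely bounded in terms of $k$ \cite{BGP21,Siebertz26}.

The algorithm of the first assertion starts from an approximate expression, for which we use the following result.

\begin{theorem}[\cite{FK22}]\label{th:approx}
Given $k$ and a graph $G$ with $n$ vertices, one can in time $2^{2^{O(k)}}n^2$ either find a $(2^{2k+1}-1)$-expression for $G$ or conclude that $\cw(G)>k$.
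\end{theorem}

\section{From NLC-Width to Automata}\label{sec:nlc}

Fix $k$ and $q$, and let $G=X\otimes Y$ with $Y$ non-empty.
We use $X$ and $Y$ for the vertex sets too.
The \emph{type} of a vertex is its label if it is in $X$, and its set if it is in $Y$.
There are $r=q+2^q$ types, and adjacency between $X$ and $Y$ depends only on the types.

Consider a step sequence $M_0\subset\dots\subset M_n$ in a $k$-good layout of $G$.
Let $\alpha_t$ and $\beta_t$ be the numbers of groups of $M_t$ contained in $X$ and in $Y$, respectively, so that $\alpha_t+\beta_t\le k$.
Let $R_t$ be the set of types that occur outside $M_t$.

Whether a vertex outside $M_t$ is adjacent to a mixed group $W$ of $M_t$ depends only on its type, since this can be tested on a member of $W$ from the opposite side.
The set of types in $R_t$ that are adjacent to $W$ is the \emph{trace} of $W$.
Distinct mixed groups of $M_t$ have distinct traces; let $T_t$ be the set of these traces.

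The sets $R_t$ decrease with $t$.
If $R_{t-1}=R_t$, then each mixed group of $M_{t-1}$ is contained in a mixed group of $M_t$ with the same trace, so $T_{t-1}\subseteq T_t$.
Hence the times split into at most
\[
\lambda=(r+1)(2^r+1)
\]
intervals on which $(R_t,T_t)$ is constant.
We call the sequence \emph{stable} if this pair is constant throughout.

To \emph{reschedule} the sequence is to replace its steps by
\[
S_1\cap X,\ \dots,\ S_n\cap X,\ S_1\cap Y,\ \dots,\ S_n\cap Y .
\]
Empty sets are omitted, and each new step carries the restriction of the layout of the step it comes from.
The rest of the layout is unchanged.

\begin{lemma}\label{lem:resched}
Suppose that the sequence is stable and that $\beta_0\le\beta_t$ and $\alpha_n\le\alpha_t$ for all $t$.
Then the rescheduled layout is $k$-good.
\end{lemma}

\begin{proof}
Write $R$ for the common value of the $R_t$.
For $0\le i,j\le n$ let $A_{i,j}=(M_i\cap X)\cup(M_j\cap Y)$.
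The types outside $A_{i,j}$ are exactly those in $R$.
We use three observations, which also hold with the roles of $X$ and $Y$ exchanged.
\begin{enumerate}
\item If $C$ is uniform in $U\subseteq S_t$, then $C\cap X$ is uniform in $U\cap X$.
Indeed, every vertex of $U\cap Y$ has a type in $R_{t-1}=R_n$, and hence has the same neighbours in $X$ as some vertex outside $U$.
\item A subset of $X$ that is uniform in $M_i$ is uniform in $A_{i,j}$.
Indeed, the complements of $M_i$ and $A_{i,j}$ contain the same vertices of $X$, and vertices of $Y$ of the same types.
\item If $W$ and $W'$ are mixed groups of $M_i$ and $M_j$ with the same trace $\rho$, then $(W\cap X)\cup(W'\cap Y)$ is uniform in $A_{i,j}$.
For the reason just given, each of its members is adjacent to exactly those vertices outside $A_{i,j}$ whose type is in $\rho$.
\end{enumerate}
By the first observation, the nodes inside the new steps have cost at most $k$.
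For the nodes along the new sequence, we claim that
\begin{equation}\label{eq:cost}
\cost(A_{t-1,j},\,S_t\cap X)\le k-\beta_t+\beta_j .
\end{equation}
Let $P$ witness that $\cost(M_{t-1},S_t)\le k$.
Start with the non-empty sets $C\cap X$ for $C\in P$.
There are at most $k-\beta_t$ of them, because each group of $M_t$ is a union of classes of $P$.

For each trace $\rho$, choose $C\in P$ containing a vertex of $X$ from the mixed group of $M_{t-1}$ with trace $\rho$.
Then $C\cap M_{t-1}$ and $C$ lie in the mixed groups with trace $\rho$ of $M_{t-1}$ and $M_t$, respectively.
In particular, different traces give different classes.
Enlarge $C\cap X$ by $W'\cap Y$, where $W'$ is the mixed group of $M_j$ with trace $\rho$.
Finally, add as separate classes the $\beta_j$ groups of $M_j$ contained in $Y$.
The result is a partition of $A_{t,j}$, and by the three observations it witnesses \eqref{eq:cost}.

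By symmetry, $\cost(A_{i,t-1},\,S_t\cap Y)\le k-\alpha_t+\alpha_i$.
The new sequence uses \eqref{eq:cost} with $j=0$ and then this bound with $i=n$.
Both bounds are at most $k$ by assumption. \qed
\end{proof}

\begin{lemma}\label{lem:sparse}
Let $d=2^{5\lambda3^{k+1}}$.
If $\nlc(G)\le k$, then $G$ has a $k$-good layout with at most $d$ phases.
\end{lemma}

\begin{proof}
Choose a $k$-good layout with the fewest forks and, subject to this, the fewest runs.
It suffices to show that the step sequence from any meet to the root visits at most $5\lambda3^{k+1}$ phases.
Suppose otherwise.
The \emph{weight} of an interval $I$ of times is the number of phases visited by the nodes $M_t$ with $t\in I$.
Some stable interval $I$ has weight at least $5\cdot3^{k+1}$.

Let $\mu(I)=\min_{t\in I}\alpha_t+\min_{t\in I}\beta_t$, so that $0\le\mu(I)\le k$.
An interval of weight at least $3e$ can be split into three consecutive parts of weight at least $e$.
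Split $I$ in this way, and if some part has a larger value of $\mu$, replace $I$ by that part and repeat.
After at most $k$ replacements we have three parts of weight at least $5$, each of which attains both minima of $I$.

Choose $s$ in the first part with $\beta_s$ minimal, and $s'$ in the third with $\alpha_{s'}$ minimal.
By Lem.~\ref{lem:resched}, rescheduling $M_s\subset\dots\subset M_{s'}$ gives a $k$-good layout.
As $M_s$ is mixed, the new mixed nodes are a path of $X$-nodes followed by a path of $Y$-nodes.
If one of $M_{s+1},\dots,M_{s'}$ was a fork, then the number of forks has decreased.
Otherwise the forks are unchanged, and these nodes met at least five runs.
Those runs are replaced by at most four: a remainder at each end and the two new paths.
Both cases contradict the choice of the layout. \qed
\end{proof}

We now describe such a layout by a finite amount of information.
Take the expression given by Lem.~\ref{lem:good} and cut it into \emph{fragments}.
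Each child of a meet gives a subexpression.
Each run, together with its steps, gives an expression with one hole.
A fragment creates only vertices of $X$ or only vertices of $Y$.

The \emph{skeleton} is obtained by replacing each fragment by a single symbol.
This symbol records whether the fragment belongs to $X$ or $Y$ and, if it has a hole, the map $[k]\to[k]$ that it applies to the labels coming from the hole.
Forks and meets keep their operations.
Thus a skeleton is a term with at most $3d$ symbols from a finite alphabet.

The \emph{kind} of a vertex consists of the position of its fragment in the skeleton, its label at the output of that fragment, and the set of labels at the hole (if there is one) to which the fragment joins it.
For two vertices in different fragments, the skeleton and the two kinds determine whether the expression makes them adjacent.
Indeed, they determine the label of each vertex at all positions above its fragment.
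Either one vertex enters the hole of the other's fragment, or the two come together at a product in the skeleton.

The \emph{profile} of a $q$-graph $X$ records whether $\nlc(X)\le k$, and lists all pairs $(\sigma,K)$ with the following properties:
\begin{itemize}
\item $\sigma$ is a skeleton with at most $3d$ symbols;
\item the $X$-symbols of $\sigma$ can be replaced by fragments with the recorded maps, so that the vertices they create, with the edges that the whole expression puts between them, form the graph $X$;
\item for this replacement, $K$ is the set of pairs (kind of $x$, type of $x$) for $x\in X$.
\end{itemize}
By the previous paragraph, these properties do not depend on how the $Y$-symbols are replaced.
There are finitely many profiles.
The profile of $X$ can be computed by exhaustive search, since we only use fragments in which every operation is a product followed by a relabelling.

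\begin{proposition}\label{prop:nlc}
The first assertion of Thm.~\ref{th:main} holds.
\end{proposition}

\begin{proof}
Let $X$ and $X'$ have the same profile, and suppose that $\nlc(X\otimes Y)\le k$.
We show that $\nlc(X'\otimes Y)\le k$.
This is clear if $Y$ is empty.
Otherwise Lem.~\ref{lem:sparse} gives an expression for $X\otimes Y$, and with it a pair $(\sigma,K)$ in the common profile.
Exchange its $X$-fragments for fragments that witness $(\sigma,K)$ for $X'$.
The edges inside $Y$ are unchanged, and those inside $X'$ are correct by the definition of profiles.
Each $x'\in X'$ has the kind and type of some $x\in X$.
Because the kinds agree, $x'$ receives the neighbours in $Y$ that $x$ had, and because the types agree, these are the correct ones.
Hence $X\equiv X'$, and the class is recognisable.

Represent each profile by the first $q$-graph that has it, in some fixed effective enumeration.
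Starting from the single vertices, apply all NLC operations to the representatives found so far and replace the results by their representatives, until nothing new appears.
This computes a finite tree automaton from $k$ and $q$.
Since $\equiv$ is a congruence, the state it reaches on an NLC $q$-expression is equivalent to the value of that expression.
We let a state be accepting if it has NLC-width at most $k$.

Given $G$, apply Thm.~\ref{th:approx} with $2k$ in place of $k$.
If $\cw(G)>2k$, then $\nlc(G)>k$.
Otherwise we obtain a $q$-expression with $q=2^{4k+1}-1$.
By (D2), the edges between the two sides of each union depend only on the labels, and they can be read off from one vertex per label and side.
This turns the expression into an NLC $q$-expression, on which we run the automaton. \qed
\end{proof}

\section{From Bin Packing to Clique-Width}\label{sec:cw}

We turn to the second assertion of Thm.~\ref{th:main}.
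Fix $k\ge59$ and let $p=k-12$.
We work with graphs whose vertices have fixed \emph{colours}, and call a derivation \emph{monochromatic} if each of its classes has a single colour.
The first lemma removes the colours.

Let $H$ be a connected graph with exactly $p$ colours.
The uncoloured graph $H^+$ consists of $2k+1$ disjoint copies of $H$ and one further vertex, a \emph{probe}, for each set of two colours.
A probe is adjacent to precisely those vertices of the copies that have one of its two colours.

\begin{lemma}\label{lem:colours}
We have $\cw(H^+)\le k$ if and only if $H$ has a monochromatic $k$-derivation.
\end{lemma}

\begin{proof}
Given a monochromatic $k$-derivation, build the copies and unite them with one class per colour.
Then add the probes one at a time, using one class for the new probe and one for the earlier probes.
These last stages need $p+2\le k$ classes.

Conversely, take a $k$-derivation of $H^+$.
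A node \emph{splits} a copy if it contains some but not all of its vertices.
Each copy split by $U$ has an edge $ab$ with $a\in U$ and $b\notin U$.
By Lem.~\ref{lem:share}, the vertices $a$ chosen for different copies are in different classes.
So a node splits at most $k$ copies.

Call a node \emph{bad} if one of its classes contains two non-probe vertices of different colours.
If some node contains a whole copy and its subtree has no bad node, then restricting to that copy proves the lemma.
Otherwise there is a minimal bad node $U$, and neither of its children contains a whole copy.
Thus $U$ meets at most $2k$ copies and is disjoint from some copy.

Take two vertices witnessing that $U$ is bad.
There are $2(p-2)>k$ probes adjacent to exactly one of them, and by Lem.~\ref{lem:share} these all lie in $U$.
They have pairwise different neighbourhoods in the copy disjoint from $U$.
They therefore occupy more than $k$ classes, a contradiction. \qed
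\end{proof}

An instance of \emph{unary bin packing} consists of positive integers $s_1,\dots,s_N$, $\ell$ and $D$, written in unary.
The question is whether $N$ items of sizes $s_1,\dots,s_N$ can be distributed among $\ell$ bins so that each bin has total size at most $D$.
This problem is NP-complete \cite{GJ79}.
Given an instance, let
\[
w=2N+1,\qquad m=\ell wD .
\]
We construct a graph $H$ with the following $p$ colours:
\begin{itemize}
\item seventeen \emph{clique colours} $\col h$, $\col z$, $\col{in}$, $\col{out}$, $\col f_1,\dots,\col f_7$, $\col g_1,\dots,\col g_6$;
\item four colours $\col c_1,\dots,\col c_4$;
\item thirteen \emph{glue colours}, and $k-46\ge13$ \emph{clock colours}.
\end{itemize}

The vertex set of $H$ consists of $2k+1$ identical \emph{units}, each of which is divided into the \emph{blocks} listed below.
The index $j$ always ranges over $[4]$, and a vertex with superscript $j$ has colour $\col c_j$.
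\begin{itemize}
\item $Q_0$ contains a vertex $h$ of colour $\col h$, one vertex of each colour $\col f_1,\dots,\col f_7$, and vertices $y_0^j$.
\item $Q_i$, for $0<i<m$, contains a vertex of colour $\col f_1$ and vertices $u_i^j$, $v_i^j$, $y_i^j$.
If $wD$ divides $i$, it also contains a vertex of colour $\col f_2$.
\item $Q_m$ contains one vertex of each colour $\col f_1,\dots,\col f_7$, and vertices $u_m^j$, $v_m^j$.
\item $Z_i$, for $0\le i<m$, contains a vertex $z_i$ of colour $\col z$.
\item Each item, of size $s$ say, has a list of $ws$ \emph{item blocks}.
Each of these contains one vertex of colour $\col{in}$, one of colour $\col{out}$, and vertices $x^j$.
It also contains one vertex of each colour $\col g_1,\col g_2,\col g_3$ if its position in the list is odd, and of each colour $\col g_4,\col g_5,\col g_6$ if it is even.
\end{itemize}
We call the $Q_i$ and $Z_i$ \emph{timeline blocks}.
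In addition to the vertices above, every block has one vertex of each glue colour, and every timeline block has one vertex of each clock colour.

The \emph{stamp} of $Q_i$ is its vertex of colour $\col f_1$, and the stamp of $Z_i$ is $z_i$.
A block $Q_i$ is a \emph{wall} if $wD$ divides $i$; this includes $Q_0$ and $Q_m$.
We order all timeline blocks of $H$ linearly, unit after unit, and within each unit by
\[
Q_0\prec Z_0\prec Q_1\prec Z_1\prec\dots\prec Z_{m-1}\prec Q_m .
\]

There are two sorts of edges.
The \emph{local edges} lie within one unit, and join
\begin{description}
\item[(L1)] each glue vertex to all other vertices of its block;
\item[(L2)] $h$ to every $z_i$, and to the $\col{in}$-vertex of the first block of every item;
\item[(L3)] $z_i$ to the stamp of $Q_{i+1}$;
\item[(L4)] the $\col{out}$-vertex of an item block to the $\col{in}$-vertex of the next block of that item.
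\end{description}
The \emph{global edges} run both within and between units, and join
\begin{description}
\item[(G1)] any two vertices of the same clique colour;
\item[(G2)] the clock vertices of a timeline block $B$ to the stamp of every $B'\succeq B$;
\item[(G3)] every vertex of colour $\col c_j$ to every vertex of colour $\col z$, with three exceptions.
A vertex $y_i^j$ is not adjacent to the $z_i$ of its own unit.
A vertex $v_i^j$ is not adjacent to the $z_{i-1}$ of its own unit.
A vertex $u_i^j$ is not adjacent to the $\col z$-vertex of any block, in any unit, that strictly precedes the block $Z_{i-1}$ of its own unit.
\end{description}

Each unit contains all colours and is connected by its local edges, and $H$ is connected by (G1).
No pair of colours occurs on both a local and a global edge, which has the following consequence.
\begin{description}
\item[(L)] If $ab$ is a local edge, then $b$ has no neighbour of the colour of $a$ in another unit.
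\end{description}

In a step sequence for $H$, a vertex $a$ of clique colour is \emph{active} at time $t$ if $\theta(a)=t$, or if $a\in M_{t-1}$ and $a$ has a local neighbour outside $M_{t-1}$.
The times at which $a$ is active form an interval.

Informally, $p$ labels are permanently taken by the colours, and twelve remain.
The glue makes each block arrive in one step, and the clocks put the timeline in order.
The vertices $y_i^j$ keep their labels until $Q_{i+1}$, where giving them up early would be too expensive.
An item block then fits only if it shares some of these labels.
By Ex.~\ref{ex:instant}, this is possible only when $z_i$ arrives.

\begin{table}[tbp]
\centering
\caption{Numbers of classes beyond one per colour, in the derivation of Lem.~\ref{lem:upper}.
The columns $\col f$, $\col c$ and $\col g$ sum over all colours with that letter.}
\label{ta:count}
\setlength{\tabcolsep}{6pt}
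\begin{tabular}{l|cccc|cc|c}
step containing & $\col h$ & $\col z$ & $\col f$ & $\col c$ & $\col g$ & $\col{in},\col{out}$ & total\\\hline
$Q_0$ & 1 & 0 & 7 & 4 & 0 & 0 & 12\\
$Q_i$, not a wall & 1 & 1 & 1 & 8 & 0 & $\le1$ & $\le12$\\
$Q_i$, a wall, $0<i<m$ & 1 & 1 & 2 & 8 & 0 & 0 & 12\\
$Q_m$ & 0 & 1 & 7 & 4 & 0 & 0 & 12\\
$Z_i$ & 1 & 1 & 0 & 4 & $\le3$ & $\le3$ & $\le12$
\end{tabular}
\end{table}

\begin{lemma}\label{lem:upper}
If the items can be packed, then $H$ has a monochromatic $k$-derivation.
\end{lemma}

\begin{proof}
Call the indices $0,\dots,m-1$ \emph{slots}, and give the $e$th bin the slots $i$ with $(e-1)wD\le i<ewD$.
Assign the blocks of each item, in order, to consecutive slots of its bin, using each slot at most once.
We add the timeline blocks in the order $\prec$, each $Z_i$ together with the item block of its unit in slot $i$, if there is one.
The very first block is $M_0$.
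This block and each step have fewer than $k$ vertices, so they can be built with singleton classes.

In each unit, let the \emph{buffer} $B_i^j$ consist of $y_i^j$, $v_{i+1}^j$ and the vertex $x^j$ in slot $i$, if there is one.
The partition $P_t$ has the following classes:
\begin{itemize}
\item a singleton for each active vertex of clique colour;
\item the set $B_i^j\cap M_t$, from the time of $Q_i$ to the time of $Q_{i+1}$ inclusive;
\item for each colour, a \emph{base} class holding all remaining vertices of that colour in $M_t$, if there are any.
\end{itemize}
Condition (D1) is clear.
Table~\ref{ta:count} counts the classes other than base classes; the rows for walls use that no item continues across a wall.
Hence $|P_t|\le p+12=k$.

It remains to check (D2) for an edge between $M_{t-1}$ and $S_t$.
Edges (L1) stay inside a step, and both ends of any other local edge form singletons.
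For (G1), the new end is a singleton and is adjacent to all other vertices of its colour.
For (G2), the new end is a stamp; it is a singleton and is adjacent to all clock vertices in $M_t$.
For (G3) there are two cases.

\emph{The step contains $Z_i$.}
The classes of colour $\col z$ are $\{z_i\}$ and the base class, which holds all earlier $\col z$-vertices.
The neighbours of $z_i$ of colour $\col c_j$ in $M_{t-1}$ form the base class of $\col c_j$, which is thus complete to $\{z_i\}$.
If $x^j$ arrives, its class $\{y_i^j,x^j\}$ is complete to the base class of $\col z$.
The edge $x^jz_i$ lies inside the step.

\emph{The step is $Q_i$.}
The vertex $y_i^j$, if present, is a singleton and is adjacent to all $\col z$-vertices in $M_t$.
If $i>0$, the classes of colour $\col z$ are $\{z_{i-1}\}$ and the base class.
The $\col z$-neighbours of $v_i^j$ in $M_t$ form that base class, which is complete to $B_{i-1}^j$.
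The only $\col z$-neighbour of $u_i^j$ in $M_t$ is $z_{i-1}$, and $u_i^j$ lies in the base class of $\col c_j$.
This class is complete to $\{z_{i-1}\}$, because the only vertices of colour $\col c_j$ in $M_t$ not adjacent to $z_{i-1}$ are $y_{i-1}^j$ and $v_i^j$, and these are in the buffer. \qed
\end{proof}

For the converse, fix an arbitrary monochromatic $k$-derivation of $H$.
We first extract a step sequence from it.

\begin{lemma}\label{lem:spine}
There is a step sequence $M_0\subset\dots\subset M_n$ ending at the root such that $M_0$ contains one unit and is disjoint from another.
\end{lemma}

\begin{proof}
Each unit split by a node $U$ has a local edge $ab$ with $a\in U$ and $b\notin U$.
By (L) and Lem.~\ref{lem:share}, the vertices $a$ chosen for different units are in different classes.
So a node splits at most $k$ units.
Let $M_0$ be a minimal node containing a whole unit.
Each of its children meets at most $k$ units, so $M_0$ is disjoint from one of the $2k+1$ units.
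Take the path from $M_0$ to the root. \qed
\end{proof}

Call these two units \emph{old} and \emph{current}, respectively.
In the old unit, choose one \emph{anchor} of each colour, taking $z_0$ for $\col z$ and $y_0^j$ for $\col c_j$.
The $p$ anchors lie in different classes of every $P_t$.
The other classes are called \emph{surplus}, and there are at most twelve of them at any time.
From now on, names of blocks and vertices refer to the current unit, on all of which $\theta$ is defined.

\begin{lemma}\label{lem:basic}
The following hold in the current unit.
\begin{enumerate}
\item A vertex of clique colour that is active at time $t$ is in a surplus class of $P_t$.
\item A vertex $v_i^j$, $y_i^j$ or $x^j$ that belongs to $S_t$ is in a surplus class of $P_t$.
\item Each block $B$ is contained in one step, whose time we denote by $\theta(B)$.
\item If $B\prec B'$ are timeline blocks, then $\theta(B)<\theta(B')$.
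\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that the vertex $a$ shares a class with its anchor.
If $a\in S_t$, then (S1) and (G1) make the anchor adjacent to itself.
If $a\in M_{t-1}$, then (S2) makes the anchor adjacent to a local neighbour of $a$, contrary to (L).

(2) The anchor of colour $\col z$ lies outside $S_t$.
It is adjacent to the given vertex but not to the anchor of colour $\col c_j$.
Apply (S1).

(3) Let $t$ be the last time at which a vertex of $B$ arrives.
One of the thirteen glue colours has no surplus class in $P_t$, so the vertex $a\in B$ of that colour shares a class with its anchor.
All other vertices of $B$ are adjacent to $a$, and none is adjacent to the anchor.
By Lem.~\ref{lem:share}, $B$ lies in one child of $M_t$, which must be $S_t$.

(4) In the same way, every timeline block has a clock vertex that shares a class with its anchor when the block arrives.
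Suppose that the old unit comes after the current one in the order $\prec$.
Then $z_0$ is adjacent to all clock vertices of $Q_0$ and to no clock anchor.
By (S1), $z_0$ arrives together with $Q_0$.
By (1) and (2), each of the thirteen colours $\col h,\col z,\col f_1,\dots,\col f_7,\col c_1,\dots,\col c_4$ then has a surplus class, which is impossible.

Hence the old unit comes first.
The stamp of $B$ is therefore adjacent to all clock anchors, and it is adjacent to no clock vertex of $B'$.
Rule (S2), applied to an anchor at time $t=\theta(B')$, puts this stamp in $M_{t-1}$. \qed
\end{proof}

We say that $y_i^j$ is \emph{released} at time $t$ if it is in the class of its anchor in $P_t$.
By (D1), it is then released at all later times.

\begin{lemma}\label{lem:peak}
At time $\theta(Q_i)$, the entries for $Q_i$ in the columns $\col h$, $\col z$, $\col f$ and $\col c$ of Table~\ref{ta:count} are lower bounds on the numbers of surplus classes.
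If $i>0$, then the bound in column $\col c$ increases by one for each $j$ such that $y_{i-1}^j$ is released at that time.
\end{lemma}

\begin{proof}
Let $t=\theta(Q_i)$; we use Lem.~\ref{lem:basic} throughout.
The $\col f$-vertices of $Q_i$ are active.
If $i<m$, then $h$ is active because of its neighbour $z_i$.
If $i>0$, then $z_{i-1}$ is active by (L3).
The vertices $v_i^j$ and $y_i^j$, where they exist, are in surplus classes.
If both exist, these classes differ by (S1), since $z_{i-1}\notin S_t$ is adjacent to $y_i^j$ and not to $v_i^j$.
This proves the first statement.

For $i>0$, the vertex $z_{i-1}$ is adjacent to $u_i^j$ but to neither $y_{i-1}^j$ nor $v_i^j$.
If also $i<m$, then $z_i\notin S_t$ is adjacent to $u_i^j$ but not to $y_i^j$.
By (S1), the class of $u_i^j$ contains none of $y_{i-1}^j$, $v_i^j$ and $y_i^j$.
If $y_{i-1}^j$ is released, this class is therefore an additional surplus class. \qed
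\end{proof}

The four columns add up to twelve for a wall, and to eleven for the other $Q_i$.
Thus at most one of the four vertices $y_{i-1}^j$ is released at time $\theta(Q_i)$, and none is if $Q_i$ is a wall.
We can now locate the items.
An item block is \emph{interior} if it is neither the first nor the last block of its item.

\begin{lemma}\label{lem:items}
The following hold in the current unit.
\begin{enumerate}
\item All blocks of an item arrive between the same two consecutive walls.
\item Each item block arrives together with some $Z_i$.
\item No two interior item blocks arrive together.
\end{enumerate}
\end{lemma}

\begin{proof}
An item block has five vertices of clique colour, and their colours differ from those counted in Lem.~\ref{lem:peak}.
It therefore cannot arrive together with any $Q_i$.

(1) By Lem.~\ref{lem:peak}, no vertex of colour $\col{in}$ or $\col{out}$ is active when a wall arrives.
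By (L4), each item thus arrives entirely before or entirely after each wall.
If it came before $Q_0$, then its first $\col{in}$-vertex would be active at time $\theta(Q_0)$, by (L2).
If it came after $Q_m$, then $h$ would be active at time $\theta(Q_m)$.
Either case gives a thirteenth surplus class.

(2) Let the block arrive at time $t$, where $\theta(Q_i)<t<\theta(Q_{i+1})$, and suppose that $z_i\notin S_t$.
Each of its vertices $x^j$ is in a surplus class.
By (S1) this class does not contain $y_i^j$, because $z_i$ is adjacent to $x^j$ and not to $y_i^j$.
So colour $\col c_j$ has at least one surplus class, and at least two unless $y_i^j$ is released.
The block contributes five further surplus classes of clique colour.

If $i+1=m$, then no $y_i^j$ is released, and we have $8+5=13$ surplus classes.
If $i+1<m$, then at most one is released, and $h$ is active because of its neighbour $z_{i+1}$.
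This gives $7+5+1=13$ surplus classes.
Both cases are impossible.

(3) Let $S_t$ contain $Z_i$ and an item block.
The vertices $h$ and $z_i$, and the four vertices $x^j$ and three $\col g$-vertices of that block, occupy nine surplus classes.
If $S_t$ contained item blocks in both odd and even positions, then the other three $\col g$-colours and the colours $\col{in}$ and $\col{out}$ would raise this to fourteen.
Hence $S_t$ does not contain two consecutive blocks of an item.

Suppose that $S_t$ contains distinct interior blocks $B$ and $B'$.
The $\col{out}$-vertex of the block preceding $B$ in its item is outside $S_t$.
It is adjacent to the $\col{in}$-vertex of $B$ and not to that of $B'$.
By (S1), these two $\col{in}$-vertices are in different classes.
The block following $B$ separates the two $\col{out}$-vertices in the same way.
All four vertices are active, so there are $9+4=13$ surplus classes, a contradiction. \qed
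\end{proof}

\begin{proposition}\label{prop:cw}
The second assertion of Thm.~\ref{th:main} holds.
\end{proposition}

\begin{proof}
Suppose that $H$ has a monochromatic $k$-derivation.
Use Lem.~\ref{lem:items}(1) to distribute the items among $\ell$ bins, one for each pair of consecutive walls.
Between two such walls there are $wD$ blocks $Z_i$.
An item of size $s$ has $ws-2$ interior blocks, and by the rest of Lem.~\ref{lem:items} all interior blocks arrive with different $Z_i$.
If the items in a bin have total size $\Sigma$, then
\[
w\Sigma-2N\le wD .
\]
As $2N<w$, it follows that $\Sigma\le D$.

Together with Lems.~\ref{lem:colours} and~\ref{lem:upper}, this shows that $\cw(H^+)\le k$ if and only if the items can be packed.
For fixed $k$, the graph $H^+$ is computable in polynomial time.
Derivations have polynomial size and can be checked in polynomial time, so the problem is NP-complete.

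For recognisability, take one item of size $s$ and one bin of capacity $D$, so that $w=3$.
Let $X_s$ be the subgraph of $H^+$ induced by all item blocks.
Label each of its vertices by its copy, its unit, its colour, and whether it lies in the first block of the item.
The number $q$ of labels depends only on $k$, and the neighbours of a vertex outside $X_s$ are determined by its label.
Thus $H^+=X_s\otimes Y_D$, where $X_s$ does not depend on $D$ and the $q$-context $Y_D$ does not depend on $s$.
We have $\cw(X_s\otimes Y_D)\le k$ exactly when $s\le D$.
For $s<s'$ the context $Y_s$ therefore distinguishes $X_s$ from $X_{s'}$, and $\equiv$ has infinite index. \qed
\end{proof}

\section{Conclusion}

We have proved that deciding whether a graph has clique-width at most $k$ is NP-complete for every fixed $k\ge59$, and that computing NLC-width is fixed-parameter tractable.
Both results come from asking whether the steps of an expression can be brought into sparse form without additional labels.
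For NLC expressions this is always possible.
For clique-width expressions, two parts of a graph may be forced to take unboundedly many steps together.

Our results do not decide the cases $4\le k\le58$ for clique-width, and we have made little effort to optimise the constant.
The function $f$ obtained for NLC-width is very large, since profiles are computed by exhaustive search.
It would be useful to have a direct dynamic programme instead.

Our reduction also leaves linear clique-width open.
It relies on steps that add several vertices at once, and these are not available in a linear expression.

\end{document}
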